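\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conjecture}[thm]{Conjecture}

\newenvironment{proof}{\medskip \noindent
{\bf Proof.}}{\hfill \rule{.5em}{1em}\par\medskip}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\CP}{{\mathbb C}{\mathbb P}}
\newcommand{\CH}{{\mathbb C}{\mathcal H}_2}
\newcommand{\ddb}{i\partial\bar\partial}
\DeclareMathOperator{\re}{Re}

\begin{document}
\sloppy
\title{Ball Quotients, Reversed Orientations, \\ and Symplectic Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An explicit compact complex-hyperbolic surface is shown to carry a
symplectic form which induces the non-complex orientation. This disproves
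LeBrun's conjectures that the Seiberg-Witten invariants vanish for
reverse-oriented complex-hyperbolic $4$-manifolds and for anti-self-dual
Einstein manifolds of negative scalar curvature. The form has type $(1,1)$,
and so also defines an indefinite K\"ahler metric. On suitable finite
covers, the number of inequivalent forms of this kind is at least
exponential in the volume.
\end{abstract}

\section{Introduction}

A smooth compact orientable $4$-manifold has two sets of Seiberg-Witten
invariants, one for each orientation, and they seldom resemble each other.
When $b^+\geq 2$, Taubes \cite{taubes} showed that a symplectic form forces
one of the invariants for the orientation it induces to equal $\pm 1$. K\"ahler surfaces
thus provide many examples with non-zero invariants. For the manifold
$\overline{X}$ obtained by reversing the orientation of a complex surface
$X$, however, non-vanishing is a serious restriction. If $X$ is of general
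type, for instance, work of Leung \cite{leung} and Kotschick \cite{kot} shows
that $X$ must then have non-negative signature.

The familiar surfaces of general type which are symplectic for both
orientations are the Kodaira fibrations and certain quotients of the bidisk. There one
changes the sign of a symplectic form in one of two complementary directions
\cite{thurston,lkod}. A compact quotient of the complex-hyperbolic plane
$\CH$ offers no such opportunity, since its metric is locally irreducible and it
is never a surface bundle over a surface \cite{kap}. In 2001, LeBrun
\cite{lebrun} made the following prediction.

\begin{conjecture}[LeBrun]\label{cx}
If $X=\CH/\Gamma$ is a compact complex-hyperbolic surface, then every
Seiberg-Witten invariant of $\overline{X}$ is zero, and no symplectic form on
$X$ induces the non-complex orientation.
\end{conjecture}

The standard metric on $\overline{X}$ is Einstein, and its self-dual Weyl
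curvature $W_+$ vanishes. Conjecture \ref{cx} is therefore a special case
of a second conjecture from the same paper.

\begin{conjecture}[LeBrun]\label{asd}
If a compact oriented $4$-manifold admits an Einstein metric with
$W_+\equiv 0$ and scalar curvature $s<0$, then each of its Seiberg-Witten
invariants is zero.
\end{conjecture}

The evidence was of two kinds. Armstrong \cite{arm} had proved that such a
metric is never almost-K\"ahler for the given orientation; equivalently, no
non-zero self-dual harmonic $2$-form has constant length. LeBrun then proved
that a non-zero Seiberg-Witten invariant would produce a self-dual harmonic
form whose length is close to constant. Later work has concentrated on his
parallel conjecture for real-hyperbolic manifolds, which we do not address.
In that setting, vanishing has been verified in examples by Agol and Lin
\cite{al}, by Battista, Ferrari and Santoro \cite{bfs}, and by Lin and Martelli
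\cite{lm1}, who have also found symplectic $4$-manifolds underlying
hyperbolic orbifolds with cone angle $\pi$ \cite{lm2}.

We will show that {\em Conjectures \ref{cx} and \ref{asd} are both false}.
The counterexample is a compact ball quotient $X$ of Euler characteristic
$36$, on which we construct a closed real $(1,1)$-form whose square is
everywhere negative. Such a form is the same thing as an indefinite K\"ahler
metric. Petean \cite{petean} left open which surfaces of general type admit
these metrics, and our example shows that they occur even on the
Bogomolov-Miyaoka-Yau line.

The surface $X$ maps holomorphically onto a curve of genus $2$, with twelve
critical points. These critical points prevent one from reversing the
orientation by Thurston's construction \cite{thurston}, in which the fibers
are made symplectic. We begin instead with a closed form $\omega_0$, built
from holomorphic $1$-forms, which {\em vanishes} on the fibers. Its square is
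automatically non-positive. It does degenerate along some surfaces, but an
algebraic identity (Lemma \ref{tangent}) gives enough control there for a
small perturbation to remove the degeneracy. The perturbation is in the spirit
of those used for fibrations and branched covers \cite{thurston,auroux}. The
main new ingredients are the form $\omega_0$ and the identity it satisfies.

\section{A Ball Quotient}
\label{ball}

In this section we construct $X$ as a branched cover of a blown-up abelian
surface. The method is due to Hirzebruch \cite{hir,bhh}, and the particular
example was suggested by the lattice with weights $(3,3,3,3,4)/8$ studied by
Livn\'e \cite{livne} and by Deligne and Mostow \cite{dm}. We claim no novelty
for the surface itself. Since we will need explicit coordinates, however, we
derive everything from scratch.

Let $C$ be the smooth projective curve of genus one given by
$$y^2=1-x^4,$$
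and let $dz=dx/y$ be its nowhere-zero holomorphic $1$-form. The function $x$
has two simple zeros, at which $dz=\pm dx$, and two simple poles, at which
$dz=\pm i\,d(1/x)$. The involution $\iota (x,y)=(-x,-y)$ preserves $dz$, and
so is a translation. It interchanges the two zeros of $x$, and also the two
poles. Thus
$$A=(C\times C)/\langle (\iota ,\iota )\rangle$$
is an abelian surface. Using subscripts to distinguish the two factors, we see
that the $1$-forms $dz_1,dz_2$ and the rational function
$$\lambda = x_1/x_2$$
all descend to $A$. The level sets of $\lambda$ form a pencil of curves
$\Theta_t\subset A$, $t\in \CP_1$. By the {\em slope} of a complex tangent
line of $A$ we will mean the value of $dz_1/dz_2\in\CP_1$ on it. Finally, set
$${\mathcal V}=\{ 0,\infty ,\pm 1,\pm i\}\subset \CP_1 .$$

\begin{lem}\label{pencil}
The pencil $\{\Theta_t\}$ consists of ample divisors, and has the following
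properties.
\begin{enumerate}
\item[(i)] There are four base points. At each of them, $\lambda$ is the ratio
of two local coordinates, and the slope of $\Theta_t$ is given by one of the
four functions $\pm t^{\pm 1}$.
\item[(ii)] If $t\notin {\mathcal V}$, then $\Theta_t$ is a smooth connected
curve of genus $3$.
\item[(iii)] If $t\in {\mathcal V}$, then $\Theta_t$ is reduced, and consists
of two elliptic curves meeting transversely in two points. Their slopes are
$0$ and $\infty$ when $t=0,\infty$, and are $t$ and $-t$ when $t^4=1$.
\end{enumerate}
\end{lem}
\begin{proof}
On $C\times C$, the zero divisor of $\lambda$ is
$\{x_1=0\}+\{x_2=\infty\}$, and its polar divisor is
$\{x_1=\infty\}+\{x_2=0\}$. These meet at the four points where
$x_1=x_2=0$ and the four points where $x_1=x_2=\infty$. At such points,
$(x_1,x_2)$ and $(1/x_2,1/x_1)$, respectively, are local coordinates with ratio $\lambda$.
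Our formulas for $dz$ at the zeros and poles of $x$ now give (i).
It follows that $\Theta_t^2=4$. Since $A$ is abelian, $\Theta_t$ is therefore
ample, connected, and of arithmetic genus $3$.

If $t\neq 0,\infty$, then $x_1,x_2\in \CC^*$ at every point of $\Theta_t$ other
than the base points, and there
\begin{equation}\label{dlog}
\frac{d\lambda}{\lambda}=\frac{y_1}{x_1}\,dz_1-\frac{y_2}{x_2}\,dz_2 .
\end{equation}
This vanishes only when $y_1=y_2=0$, which forces $t^4=1$. This proves (ii).

If $t^4=1$, the inverse image of $\Theta_t$ in $C\times C$ is reduced, by
(\ref{dlog}), and consists of the two graphs $(x_1,y_1)=(tx_2,\pm y_2)$. These
have slopes $\pm t$, each is invariant under $(\iota,\iota)$, and they cross at
the four points where $y_2=0$. If $t=0$ or $\infty$, the inverse image consists
of two curves of slope $0$ and two of slope $\infty$, again with four
crossings, and $(\iota,\iota)$ interchanges the two curves of each slope.
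Passing to the quotient proves (iii).
\end{proof}

We have thus found twelve elliptic curves in $A$, two for each slope in
$\mathcal V$. Let $D'$ be the sum of the six with slopes $0,1,i$, and let $D''$
be the sum of the other six. Each singular member of the pencil has one
component in $D'$ and one in $D''$. Since each of the maps
$t\mapsto \pm t^{\pm 1}$ permutes $\mathcal V$, exactly one curve of each slope
passes through any given base point. Hence $D'$ and $D''$ both have
multiplicity $3$ there.

Let $\pi :\hat{A}\to A$ be the blow-up at the four base points, with exceptional
divisor $\hat{E}$. Then $\lambda :\hat{A}\to \CP_1$ is holomorphic, its fiber
class is $F=\pi^*\Theta_t-\hat{E}$, and the four components of $\hat{E}$ are
sections. The proper transforms $\hat{D}'$ and $\hat{D}''$ are each a disjoint
union of six elliptic curves, and together they make up the six singular
fibers. The divisor
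$$\Delta =\hat{D}'+\hat{D}''+\hat{E}$$
has normal crossings, with $12+24=36$ double points.

Two elliptic curves in $A$ with the same slope are translates of each other.
Thus $D'$ is algebraically equivalent to twice a divisor, and because
$\mathrm{Pic}^0(A)$ is divisible, it is also linearly equivalent to twice a
divisor. The same is then true of $\hat{D}'+\hat{E}=\pi^*D'-2\hat{E}$. We may
therefore fix a rational function $\gamma$ on $\hat{A}$ for which the first of
the following congruences holds; the second is clear.
\begin{equation}\label{parity}
\mathrm{div}\,\gamma \equiv \hat{D}'+\hat{E}, \qquad
\mathrm{div}\,\big(\lambda (1-\lambda^4)\big)\equiv \hat{D}'+\hat{D}''
\pmod 2 .
\end{equation}

\begin{defn}\label{surface}
Let $\rho :X\to \hat{A}$ be the normalization of $\hat{A}$ in the field
obtained by adjoining $\sqrt{\gamma}$ and $\mu =\sqrt{\lambda (1-\lambda^4)}$
to its function field.
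\end{defn}

\begin{prop}\label{uniform}
The surface $X$ is smooth, and is a compact quotient $\CH /\Gamma$ of the
complex-hyperbolic plane by a freely acting group. Its Euler characteristic and
signature are $\chi (X)=36$ and $\tau (X)=12$.
\end{prop}
\begin{proof}
By (\ref{parity}), $\rho$ is a connected Galois cover with group
${\mathbb Z}_2\oplus {\mathbb Z}_2$, branched exactly along $\Delta$. The
monodromies around $\hat{D}'$, $\hat{D}''$ and $\hat{E}$ are $(1,1)$, $(0,1)$
and $(1,0)$, any two of which are independent. Consequently, if $(w_1,w_2)$ are
local coordinates in which $\Delta=\{w_1=0\}$ or $\Delta =\{ w_1w_2=0\}$, then
\begin{equation}\label{roots}
(\sqrt{w_1},w_2)\qquad \mbox{or}\qquad (\sqrt{w_1},\sqrt{w_2}),
\end{equation}
respectively, are local coordinates on $X$. In particular, $X$ is smooth.

Since $K_{\hat{A}}=\hat{E}$, the ramification formula gives
$$2K_X=\rho^*(2\hat{E}+\Delta )=3\rho^*(2F+\hat{E}).$$
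Now $2F+\hat{E}=\pi^*\Theta_t+F$ is the pull-back of an ample class by the
finite map $(\pi ,\lambda ):\hat{A}\to A\times \CP_1$. Hence $K_X$ is ample.
Moreover $F^2=0$, $F\cdot \hat{E}=4$ and $\hat{E}^2=-4$, so that
$$c_1^2(X)=\frac{9}{4}\cdot 4\cdot (2F+\hat{E})^2=108 .$$
On the other hand, a point of $\hat{A}$ has $4$, $2$ or $1$ inverse images
according as it lies on $0$, $1$ or $2$ branches of $\Delta$. Thus
$$\chi (X)=4\chi (\hat{A})-2\big[\chi (\hat{D}')+\chi (\hat{D}'')+\chi (\hat{E})\big]+36
=16-16+36=36 .$$
By Yau's theorem \cite{yau}, a compact complex surface with ample canonical
bundle and $c_1^2=3\chi$ has the unit ball as its universal cover. Finally,
$\tau =(c_1^2-2\chi )/3=12$.
\end{proof}

The functions $\lambda$ and $\mu$ define a holomorphic map
$$f:X\to B$$
onto the Bolza curve $B$, the smooth projective curve of genus $2$ given by
$\mu^2=\lambda (1-\lambda^4)$. Set
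$$E=\rho^{-1}(\hat{E}), \qquad N=\rho^{-1}(\hat{D}'\cap \hat{D}'').$$
Then $N$ consists of twelve points, none of which lies on $E$. Each component
of $\hat{E}$ is doubly covered by one component of $E$, with branching over
$\mathcal V$, and $\rho^*\hat{E}=2E$. Thus $E$ consists of four disjoint smooth
curves of genus $2$ and self-intersection $-1$.

\begin{lem}\label{local}
Let $o\in X$, let $t=\lambda (o)$, and let $\xi$ be a local coordinate on $B$
centered at $f(o)$, which we also regard as a function on $X$.
\begin{enumerate}
\item[(i)] If $o\notin E\cup N$, then $d\xi\neq 0$ at $o$, and near $o$ the
fiber of $f$ is mapped by $\pi\circ\rho$ isomorphically onto an open subset of the smooth
locus of $\Theta_t$.
\item[(ii)] If $o\in N$, there are coordinates $(u,v)$ centered at $o$ such that
$u^2$ and $v^2$ are affine coordinates on $A$ which vanish on the two components
of $\Theta_t$, and such that $\xi /uv$ is holomorphic and non-zero.
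\item[(iii)] If $o\in E$, there are coordinates $(\xi ,v)$ centered at $o$ in which
$E=\{ v=0\}$ and
$$dz_j=d(v^2\zeta_j), \qquad j=1,2.$$
Here $\zeta_1,\zeta_2$ are holomorphic functions with no common zero, and along
$E$ the ratio $\zeta_1/\zeta_2$ is one of the functions $\pm\lambda^{\pm 1}$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\ell$ be a coordinate on $\CP_1$ centered at $t$. The choice of $\xi$ is
immaterial, so we may take $\xi =\ell$ if $t\notin {\mathcal V}$, and
$\xi =\sqrt{\ell}$ if $t\in {\mathcal V}$.

In case (i), there are coordinates $(\ell ,w)$ on $\hat{A}$, and $(\xi ,w)$ are
then coordinates on $X$ by (\ref{roots}). In case (ii), the components of
$\Theta_t$ are elliptic curves, and so are locally the zero sets of affine
coordinates $w_1,w_2$ on $A$. As $\Theta_t$ is reduced, $\ell /w_1w_2$ is a unit, and we
take $u=\sqrt{w_1}$, $v=\sqrt{w_2}$. In case (iii), there are coordinates
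$(\ell ,w)$ on $\hat{A}$ with $\hat{E}=\{w=0\}$. Let $z_j$ be the local
primitive of $dz_j$ on $A$ which vanishes at the base point. By the definition of
the blow-up, $z_j=w\zeta_j$, where along $\hat{E}$ the vector
$(\zeta_1,\zeta_2)$ is non-zero and tangent to the corresponding member of the
pencil. Now take $v=\sqrt{w}$ and use Lemma \ref{pencil}(i).
\end{proof}

This is all that we need to know about $X$ in order to prove our main result.

\begin{main}\label{counter}
The compact complex-hyperbolic surface $X$ of Definition \ref{surface} carries
a symplectic form of type $(1,1)$ which induces the non-complex orientation.
Moreover, $b^+(\overline{X})\geq 2$, and $\overline{X}$ has a spin$^c$
structure with Seiberg-Witten invariant $\pm 1$.
\end{main}

\section{Indefinite K\"ahler Forms}
\label{forms}

Throughout this section, the sign of a $4$-form refers to the {\em complex}
orientation. A real $(1,1)$-form $\omega$ on a complex surface corresponds to a
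Hermitian form, and $\omega\wedge\omega$ has the sign of its determinant. Thus
$\omega\wedge\omega<0$ at a point exactly when $\omega$ is positive on one
complex tangent line there and negative on another.

Consider the holomorphic $1$-forms
$$\alpha_1=e^{i\pi /4}(dz_1-i\,dz_2), \qquad \alpha_2=e^{i\pi /4}(dz_1+i\,dz_2)$$
on $A$, and the holomorphic $1$-forms
$$\beta_1=\frac{d\lambda}{\mu}, \qquad \beta_2=\frac{\lambda\,d\lambda}{\mu}$$
on $B$. Pulling them back to $X$, we obtain a closed real $(1,1)$-form
\begin{equation}\label{omega}
\omega_0=i\sum_{j=1}^2\left(\alpha_j\wedge\bar{\beta}_j+\beta_j\wedge\bar{\alpha}_j\right).
\end{equation}

Given a local coordinate $\xi$ on $B$, write $\beta_1=p\,d\xi$ and
$\beta_2=q\,d\xi$. The holomorphic functions $p(\xi )$ and $q(\xi )$ have no
common zero, since $\beta_1,\beta_2$ span the canonical system of $B$, and
$\lambda =q/p$. Setting
\begin{equation}\label{alpha}
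a=\bar{q}+\bar{p},\qquad b=i(\bar{q}-\bar{p}),\qquad
\alpha =e^{i\pi /4}(a\,dz_1+b\,dz_2),
\end{equation}
we have $\alpha =\bar{p}\,\alpha_1+\bar{q}\,\alpha_2$, and hence
\begin{eqnarray}
\omega_0&=&i\,(\alpha\wedge d\bar{\xi}+d\xi\wedge\bar{\alpha}),\label{split}\\
\omega_0\wedge\omega_0&=&-2\,(\alpha\wedge d\xi )\wedge\overline{(\alpha\wedge d\xi )}
~\leq ~0 .\label{square}
\end{eqnarray}
Thus $\omega_0$ is a symplectic form of the desired orientation wherever
$\alpha\wedge d\xi\neq 0$. Notice that the $(1,0)$-form $\alpha$ is not
holomorphic. Along any one fiber of $f$, however, its coefficients $a$ and $b$
are constant, so there it is the pull-back of a translation-invariant form on
$A$.

\begin{lem}\label{positive}
The function
$$Q=(qa+pb)(qa-pb)(pa+qb)(pa-qb)$$
has positive real part. In particular, $a\,dz_1+b\,dz_2$ is non-zero on every
line of slope $\pm\lambda^{\pm 1}$.
\end{lem}
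\begin{proof}
Put $S=p^4+q^4$ and $P=p^2q^2$, and note that these have no common zero. Then
$Q=P(a^4+b^4)-Sa^2b^2$, while (\ref{alpha}) gives
$$a^4+b^4=2\bar{S}+12\bar{P},\qquad a^2b^2=2\bar{P}-\bar{S}.$$
Hence
$$Q=|S|^2+12|P|^2+2(P\bar{S}-S\bar{P}),$$
and the last term is purely imaginary. For the second claim, observe that the
four factors of $Q$ are the values of $a\,dz_1+b\,dz_2$ on the vectors
$(q,\pm p)$ and $(p,\pm q)$.
\end{proof}

By Lemma \ref{local}, $\alpha$ vanishes at every point of $E\cup N$. The set
where $\omega_0$ degenerates is therefore a disjoint union $Z\cup N\cup E$,
where
$$Z=\{ o\in X-(E\cup N)~|~\alpha\wedge d\xi =0\mbox{ at }o\} .$$
We examine these three pieces in turn. At a point of $Z$ we have
$\alpha =h\,d\xi$ for a unique $h\in\CC$, and so
\begin{equation}\label{rankone}
\omega_0=2(\re h)\;i\,d\xi\wedge d\bar{\xi}.
\end{equation}
The whole construction depends on the fact that this is never zero.

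\begin{lem}\label{tangent}
At every point of $Z$,
\begin{equation}\label{key}
h^4=-Q,
\end{equation}
and consequently $\re h\neq 0$. Moreover, the restriction of $\alpha$ to the
fiber of $f$ has a simple zero at each such point.
\end{lem}
\begin{proof}
If $t\in{\mathcal V}$, both components of $\Theta_t$ have slopes of the form
$\pm t^{\pm 1}$. Lemmas \ref{positive} and \ref{local}(i) therefore show that
$Z$ has no points with $\lambda\in{\mathcal V}$. At a point of $Z$, it follows
that $X\to A$ is a local biholomorphism, and that $\lambda$, $\mu$, $p$, $x_1$ and
$x_2$ are all finite and non-zero. (Here we have chosen a lift to
$C\times C$.) Since $d\xi =d\lambda /(p\mu )$, formula (\ref{dlog}) turns the
equation $\alpha =h\,d\xi$ into
$$a=m\,\frac{y_1}{x_1},\qquad b=-m\,\frac{y_2}{x_2},\qquad\mbox{where}\quad
m=e^{-i\pi /4}\,\frac{h\lambda}{p\mu}.$$
Using $y_j^2=1-x_j^4$ and $x_1=\lambda x_2$, we obtain
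$$a^2=m^2\,\frac{1-\lambda^4x_2^4}{\lambda^2x_2^2},\qquad
b^2=m^2\,\frac{1-x_2^4}{x_2^2},$$
and hence
$$\lambda^2a^2-b^2=m^2(1-\lambda^4)\,x_2^2,\qquad
a^2-\lambda^2b^2=\frac{m^2(1-\lambda^4)}{\lambda^2x_2^2}.$$
When these are multiplied, $x_2$ drops out. As $q=\lambda p$ and
$\mu^4=\lambda^2(1-\lambda^4)^2$, we conclude that
$$Q=p^4(\lambda^2a^2-b^2)(a^2-\lambda^2b^2)
=\frac{p^4m^4\mu^4}{\lambda^4}=-h^4 .$$
A purely imaginary number has non-negative fourth power, so Lemma
\ref{positive} implies that $\re h\neq 0$.

Now freeze $a$ and $b$ at their values at the given point, and regard $\alpha$
as a holomorphic $1$-form on $A$. Its restriction to the smooth genus-$3$ curve
$\Theta_t$ through the point is non-zero at the base points, by Lemmas
\ref{pencil}(i) and \ref{positive}. It therefore has exactly four zeros, counted
with multiplicity. Our point is one of them, and there $\alpha =c\,d\lambda$,
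where $c=h/(p\mu )\neq 0$. The automorphism of $A$ induced by
$(x,y)\mapsto (ix,y)$ on both factors preserves $\lambda$ and multiplies
$\alpha$ by $i$. Its powers carry our point to points of $\Theta_t$ where
$\alpha =i^kc\,d\lambda$, $k=0,1,2,3$. These are four distinct zeros, so each is
simple.
\end{proof}

The identity (\ref{key}) also controls $\omega_0$ at the critical points of $f$.

\begin{lem}\label{node}
At each point of $N$ there are centered holomorphic coordinates $(u,v)$ such
that, with $r^2=|u|^2+|v|^2$,
$$\alpha =u\,du+v\,dv+O(r^2),\qquad d\xi =\kappa\,(v\,du+u\,dv)+O(r^2),$$
where $\kappa$ is a constant with $\re\kappa\neq 0$.
\end{lem}
\begin{proof}
In the coordinates of Lemma \ref{local}(ii), each $dz_j$ is a constant linear
combination of $u\,du$ and $v\,dv$. Thus
$\alpha =a_1(\xi )\,u\,du+a_2(\xi )\,v\,dv$ for smooth functions $a_1,a_2$. By
Lemmas \ref{pencil}(iii) and \ref{positive}, $a_1(0)$ and $a_2(0)$ are non-zero,
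and after multiplying $u$ and $v$ by constants we may assume that both equal
$1$. This gives the stated expansions, with $\kappa\neq 0$.

It follows that
$$\alpha\wedge d\xi =\left[\kappa\,(u^2-v^2)+O(r^3)\right]du\wedge dv .$$
Fix $\delta\in (0,1)$. For all sufficiently small $u\neq 0$, the expression in
brackets, as a function of $v$, has winding number $1$ around the circle
$|v-u|=\delta |u|$, and so vanishes somewhere inside it. Hence there is a sequence
of points of $Z$ which tends to the origin and along which $v/u\to 1$.
Comparing coefficients of $du$ in $\alpha =h\,d\xi$ shows that $h\to 1/\kappa$ along this
sequence. Thus $\kappa^{-4}=-Q(0)$ by (\ref{key}), and Lemma \ref{positive} shows
that $\kappa$ is not purely imaginary.
\end{proof}

\begin{lem}\label{section}
Near each point of $E$ there are two continuous fields of complex tangent lines
$L_1,L_2$, on each of which $\omega_0$ vanishes, such that $L_1=TE$ and
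$L_2=\ker df$ along $E$. Moreover, $Z$ is disjoint from a neighborhood of $E$.
\end{lem}
\begin{proof}
In the coordinates of Lemma \ref{local}(iii), we have
$\alpha =v\tilde{\alpha}$, where
$$\tilde{\alpha}=e^{i\pi /4}\left[\,2(a\zeta_1+b\zeta_2)\,dv
+v\,(a\,d\zeta_1+b\,d\zeta_2)\right].$$
Along $E$ this is a non-zero multiple of $dv$, by Lemma \ref{positive}. Thus
$\tilde{\alpha}\wedge d\xi\neq 0$ near $E$, which proves the last claim. By
(\ref{split}), we may take $L_1=\ker\tilde{\alpha}$ and $L_2=\ker d\xi$.
\end{proof}

We now construct the perturbation. It involves a free choice of sign for each
component of $E$, and we will later want to make these choices on covering
spaces. So let $Y\to X$ be any finite unbranched covering, and let us use the
same letters $\omega_0$, $f$, $Z$, $N$, $E$ for the pull-backs of these objects
to $Y$. The last three lemmas are local statements, and remain valid on $Y$.
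The components $E_1,\ldots ,E_k$ of $E\subset Y$ are disjoint smooth curves of
negative self-intersection.

\begin{prop}\label{perturb}
For any signs $\sigma_1,\ldots ,\sigma_k\in\{\pm 1\}$, there is a closed real
$(1,1)$-form $\omega_1$ on $Y$ such that
\begin{enumerate}
\item[(a)] at every point of $E_j$, the form $\sigma_j\omega_1$ is positive on
$TE_j$ and negative on $\ker df$;
\item[(b)] on a neighborhood of $N$, $\omega_0\wedge\omega_1\leq 0$ and
$\omega_1\wedge\omega_1<0$; and
\item[(c)] at every point of $Z$, $\omega_0\wedge\omega_1<0$.
\end{enumerate}
\end{prop}
\begin{proof}
Choose pairwise disjoint neighborhoods of the curves $E_j$ and of the points of
$N$.

The line bundle ${\mathcal O}(E_j)$ has negative degree on $E_j$, so its
restriction to $E_j$ has a Hermitian metric of negative curvature. Extend this
metric to $Y$ so that the tautological section $e_j$ has unit length outside a
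compact subset of the chosen neighborhood. Its Chern form is then a closed real
$(1,1)$-form which is supported in this neighborhood and negative on $TE_j$. The
form $\ddb\|e_j\|^2$ is also supported there. At points of $E_j=\{v=0\}$ it is a
positive multiple of $i\,dv\wedge d\bar{v}$, and so is zero on $TE_j$ and
positive on $\ker df$. Adding a large multiple of it to the Chern form, we
obtain a closed real $(1,1)$-form $\psi_j$ which, along $E_j$, is negative on
$TE_j$ and positive on $\ker df$.

Next, let $\varphi$ be a smooth real function, supported in the chosen
neighborhoods of the points of $N$, which near each of these points equals
$(\re\kappa )(u\bar{v}+v\bar{u})$ in the coordinates of Lemma \ref{node}. Set
$$\psi =\ddb\varphi -\sum_j\sigma_j\psi_j .$$
Then $\psi$ satisfies (a). Near a point of $N$,
$$\psi =(\re\kappa )\;i\,(du\wedge d\bar{v}+dv\wedge d\bar{u}),$$
while the coefficient of $i\,du\wedge d\bar{v}$ in $\omega_0$ is
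$\bar{\kappa}|u|^2+\kappa |v|^2+O(r^3)$, by (\ref{split}) and Lemma \ref{node}.
Writing $\Omega =(i\,du\wedge d\bar{u})\wedge (i\,dv\wedge d\bar{v})$, we
therefore have
\begin{equation}\label{mixed}
\psi\wedge\psi =-2(\re\kappa )^2\,\Omega ,\qquad
\omega_0\wedge\psi =\left[-2(\re\kappa )^2r^2+O(r^3)\right]\Omega .
\end{equation}
Since $\re\kappa\neq 0$, the form $\psi$ also satisfies (b).

It remains to correct $\psi$ along the set
$$Z'=\{ o\in Z~|~\omega_0\wedge\psi\geq 0\mbox{ at }o\} .$$
This set is closed in $Z$, and it avoids a neighborhood of $E\cup N$, by Lemma
\ref{section} and (\ref{mixed}). As $Z\cup N\cup E$ is compact, so is $Z'$.
Given $o\in Z'$, choose holomorphic coordinates $(\xi ,w)$ on a neighborhood $U$ of $o$
which is disjoint from $E\cup N$, and write
$$\alpha =G\,dw+H\,d\xi .$$
Here $G$ and $H$ are smooth, $G$ is holomorphic in $w$, and
$Z\cap U=\{ G=0\}$. By Lemma \ref{tangent}, both $\re H$ and
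$\partial G/\partial w$ are non-zero on $Z\cap U$. Let $\eta\geq 0$ be a smooth
function with compact support in $U$ and with $\eta (o)>0$, and set
$$\varphi_o=-\eta\,(\re H)\,|G|^2 .$$
At points of $Z\cap U$, equation (\ref{rankone}) shows that only the derivative
$\partial^2\varphi_o/\partial w\,\partial\bar{w}$ contributes to
$\omega_0\wedge\ddb\varphi_o$. Since $G=0$ at these points, we get
$$\omega_0\wedge\ddb\varphi_o=-2\eta\,(\re H)^2
\left|\frac{\partial G}{\partial w}\right|^2
(i\,d\xi\wedge d\bar{\xi})\wedge (i\,dw\wedge d\bar{w}).$$
Thus $\omega_0\wedge\ddb\varphi_o$ is non-positive on all of $Z$, and is negative
near $o$. By compactness, some finite sum $\Phi$ of the functions $\varphi_o$
satisfies $\omega_0\wedge\ddb\Phi\leq 0$ on $Z$, with strict inequality on $Z'$.
For a sufficiently large constant $T$, the form
$$\omega_1=\psi +T\,\ddb\Phi$$
then satisfies (c). It agrees with $\psi$ near $E\cup N$, and so still satisfies
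(a) and (b).
\end{proof}

\begin{thm}\label{indefinite}
Let $Y\to X$ be a finite unbranched covering, and assign a sign $\sigma_j$ to each
component $E_j$ of the inverse image of $E$. Then $Y$ carries a closed real
$(1,1)$-form $\omega$ such that $\omega\wedge\omega<0$ everywhere, and such that
$\sigma_j\omega$ restricts to a positive area form on each $E_j$.
\end{thm}
\begin{proof}
With $\omega_1$ as in Proposition \ref{perturb}, set
$\omega =\omega_0+\varepsilon\omega_1$, where $\varepsilon >0$. By (\ref{square}),
\begin{equation}\label{expand}
\omega\wedge\omega\leq 2\varepsilon\,\omega_0\wedge\omega_1
+\varepsilon^2\,\omega_1\wedge\omega_1 .
\end{equation}
We claim that every $o\in Y$ has a neighborhood, independent of $\varepsilon$,
on which $\omega\wedge\omega<0$ for all sufficiently small $\varepsilon$.

If $o\notin Z\cup N\cup E$, this holds because $\omega_0\wedge\omega_0<0$ at
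$o$. If $o\in Z$, then $\omega_0\wedge\omega_1<0$ on a compact neighborhood of
$o$, by (c), and the claim follows from (\ref{expand}). If $o\in N$, it follows
from (b) and (\ref{expand}). Finally, suppose that $o\in E$. By (a) and
continuity, $\omega_1$ has opposite signs on the lines $L_1$ and $L_2$ of Lemma
\ref{section} throughout a neighborhood of $o$. Since $\omega_0$ vanishes on
these lines, $\omega$ also has opposite signs on them, and so
$\omega\wedge\omega<0$ on this neighborhood for every $\varepsilon >0$.

Because $Y$ is compact, a single small $\varepsilon$ now works everywhere. The
last assertion follows from (a), since $\omega =\varepsilon\omega_1$ along $E$.
\end{proof}

\section{Non-Vanishing Theorems}

We will use Taubes' theorem \cite{taubes} in the following form. Let
$(M,\omega )$ be a compact connected symplectic $4$-manifold, oriented by
$\omega\wedge\omega$, and suppose that $b^+(M)\geq 2$. Then the spin$^c$
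structure determined by an $\omega$-compatible almost-complex structure has
Seiberg-Witten invariant $\pm 1$.

If $Y\to X$ is a connected covering of degree $n$, then Proposition
\ref{uniform} gives
\begin{equation}\label{bplus}
b^+(\overline{Y})=\frac{\chi (Y)-\tau (Y)}{2}-1+b_1(Y)\geq 12n-1\geq 11 .
\end{equation}
The form $\omega$ of Theorem \ref{indefinite} is symplectic and induces the
orientation of $\overline{Y}$, so Taubes' theorem applies to it. Taking $Y=X$
proves Theorem \ref{counter}, and with it the failure of Conjectures \ref{cx}
and \ref{asd}.

In fact, there can be a great many non-zero invariants. Changes of sign have
been used to produce inequivalent symplectic forms by McMullen and Taubes
\cite{mt}, LeBrun \cite{lkod} and Smith \cite{smith}, and the signs $\sigma_j$
can be used in the same way. Let us call two symplectic forms
{\em equivalent} if they are related by diffeomorphisms and by deformations
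through symplectic forms.

\begin{main}\label{many}
For each $n\geq 1$, there is a compact reverse-oriented complex-hyperbolic
$4$-manifold $M_n$, with $\chi (M_n)=36n$, which carries $16^n$
orientation-compatible symplectic forms with distinct first Chern classes in
$H^2(M_n,{\mathbb R})$. In particular, at least $16^n$ spin$^c$ structures on
$M_n$ have Seiberg-Witten invariant $\pm 1$. These forms represent at least
$c\,16^n/n$ equivalence classes, where $c>0$ is independent of $n$.
\end{main}
\begin{proof}
Choose a connected covering $A_n\to A$ of degree $n$, and set
$Y=X\times_AA_n$. This is an unbranched $n$-fold cover of $X$. It is also a finite
branched cover of the connected surface $\hat{A}\times_AA_n$, onto which each of
its components must map. Since a point lying over $\hat{D}'\cap\hat{D}''$ has
only one inverse image, $Y$ is connected. Set $M_n=\overline{Y}$.

Each of the four components of $E\subset X$ maps to a point of $A$, and so lifts
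to $n$ disjoint copies of itself. We thus obtain curves $E_1,\ldots ,E_{4n}$ of
genus $2$, each of self-intersection $+1$ in $M_n$. For each of the $2^{4n}$
choices of signs, Theorem \ref{indefinite} provides a symplectic form $\omega$
on $M_n$ for which every $E_j$ is a symplectic submanifold. If $[E_j]$ denotes
the class given by the complex orientation, the symplectic orientation gives
the class $\sigma_j[E_j]$. The adjunction formula therefore reads
$$\langle c_1(M_n,\omega ),\sigma_j[E_j]\rangle =\chi (E_j)+E_j\cdot E_j=-2+1=-1 .$$
Thus the first Chern class determines all of the signs. Together with
(\ref{bplus}) and Taubes' theorem, this proves the first two assertions.

Equivalent forms have Chern classes in the same orbit of the diffeomorphism
group. By Mostow rigidity \cite{mostow}, every self-diffeomorphism of $M_n$ is
homotopic to an isometry. By the Kazhdan-Margulis theorem \cite{km}, the
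covolumes of lattices in the isometry group of $\CH$ have a positive lower
bound. Since the volume of $M_n$ is proportional to $n$, its isometry group thus
has order at most $n/c$ for some constant $c>0$. Each equivalence class
therefore contains at most $n/c$ of our forms.
\end{proof}

Finally, we return to harmonic forms. For a compact oriented Riemannian
$4$-manifold $(M,g)$ with $b^+\geq 1$, LeBrun introduced the invariant
$$\nu (M,g)=\inf_{\phi}\frac{\int_M\big|d\sqrt{|\phi |}\big|^2\,d\mathrm{vol}_g}
{\int_M|\phi |\,d\mathrm{vol}_g},$$
where $\phi$ ranges over the non-zero self-dual harmonic $2$-forms. Suppose that
$g$ is an anti-self-dual Einstein metric with $s=-12$, and that $b^+\geq 2$.
Armstrong's theorem then gives $\nu >0$, while the main theorem of \cite{lebrun} says
that all the Seiberg-Witten invariants vanish if $\nu\geq 2-\sqrt{3}$. It was
suggested there that a quantitative form of Armstrong's theorem might close the
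gap between these statements. Combining LeBrun's theorem with Theorem \ref{many}
shows that this cannot be done in general.

\begin{cor}
If $g$ is the complex-hyperbolic metric on $M_n$, scaled so that $s=-12$, then
$\nu (M_n,g)<2-\sqrt{3}$.
\end{cor}

Not every ball quotient behaves like $X$. If $X'$ is a compact ball quotient and
$\overline{X'}$ is almost-complex, then $\chi (X')-\tau (X')=2\tau (X')$ is
divisible by $4$. A ball quotient of odd signature therefore has no symplectic
form inducing the non-complex orientation. This obstruction disappears in any
cover of even degree, however, and all of our examples lie in a single
commensurability class. Does every compact complex-hyperbolic surface have a
finite cover which is symplectic for both orientations?

\end{document}
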